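\documentclass[a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\title{\textbf{Fourier decay of equilibrium states\\ for basic sets in any dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for an open and dense set of smooth hyperbolic basic sets in any dimension, all equilibrium states have power Fourier decay. No conformality, bunching or volume preservation is assumed. On surfaces, decay in the unstable direction holds unless the stable holonomies are affine to infinite order. On the two-torus, this determines exactly which equilibrium states of which smooth Anosov maps have such decay. The proof replaces the sum-product phenomenon by an elementary flattening argument in a space of functions built from the jets of the stable lamination.
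\end{abstract}

\section{Introduction}

Let $f$ be a $C^\infty$ diffeomorphism of a Riemannian manifold $M$. Let $\Omega$ be a \emph{basic set}: an infinite, compact, locally maximal, transitive hyperbolic set, with splitting $E^u\oplus E^s$ of dimensions $d_u,d_s$. Equilibrium states are always associated to H\"older potentials. We study the following property.

\begin{definition}
An equilibrium state $\mu$ has \emph{power decay in the unstable direction for $C^N$ phases} if, for each $\alpha\in(0,1)$, there are $C,\rho>0$ such that
$$\Big|\int_\Omega e^{i\xi\psi}\chi\,d\mu\Big|\le C\xi^{-\rho}$$
whenever $\xi\geq 1$, $\psi$ is real valued, and
$$\|\psi\|_{C^N}+\|\chi\|_{C^\alpha}+\Big(\inf_{\Omega\cap\operatorname{supp}\chi}|d\psi_{|E^u}|\Big)^{-1}\le\xi^\rho .$$
\end{definition}

If this holds for both $f$ and $f^{-1}$, then $\mu$ has \emph{positive lower Fourier dimension}: there is $\rho>0$ such that $\int e^{i\zeta\cdot\varphi}\chi\,d\mu=O(|\zeta|^{-\rho})$ for every smooth chart $\varphi$ and every bump function $\chi$ in its domain. To see it, split $\chi$ into two H\"older pieces, according to whether $d(\zeta\cdot\varphi)$ is large on $E^u$ or on $E^s$.

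For conformal expanding maps, the theory initiated by Bourgain and Dyatlov \cite{BD17} is well developed \cite{SS20,ARW23,BS23,BKS24}, and \cite{BKS24} also covers carpet-like systems. For diffeomorphisms, Leclerc \cite[Theorem 4.1.5]{Le24} proved power decay when $d_u=1$, conditionally on a non-concentration bound (QNL) for a temporal distance function $\Delta$. He obtained unconditional results for bunched nonlinear attractors \cite[Theorem 4.1.8]{Le24}, and then, by establishing (QNL), for nonlinear \emph{area-preserving} maps of surfaces \cite{Le25}. Leclerc and Ren \cite{LR26} treat analytic skew products over the circle. To our knowledge, general surface maps and general basic sets with $d_u\ge2$ were not covered.

Our hypotheses are qualitative. A \emph{piece} is an open subset $O$ of an unstable manifold of $\Omega$ that meets $\Omega$. Let $\pi^s$ be the projection on $E^s$ along $E^u$.

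\begin{definition}
The \emph{Non-Degeneracy} condition (ND) asks that there be no piece $O$ for which $O\cap\Omega$ lies in a smooth hypersurface of $O$.

The \emph{Non-Smoothness} condition (NS) asks that there be no piece $O$ carrying a smooth section $\lambda$ of $T^*M$, nowhere zero on $TO$, and a smooth section $w$ of $TM$, nowhere tangent to $O$, with $\lambda(\pi^sw)=0$ on $O\cap\Omega$.
\end{definition}

Condition (ND) is automatic when $d_u=1$ and when $\Omega$ is an attractor, in particular for Anosov maps. Condition (NS) says that no scalar component of $E^s$ is smooth along an unstable manifold. Here are our main results.

\begin{theorem}\label{main}
Suppose (ND) and (NS). Then every equilibrium state on $\Omega$ has power decay in the unstable direction for $C^N$ phases, for some $N$. If $d_u=1$, any $N=1+\beta>1$ is admissible.
\end{theorem}

\begin{theorem}\label{generic}
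Let $\mathfrak U$ be a neighborhood of $f$ on which $\Omega$ has a continuation. Then (ND) and (NS) hold on a $C^\infty$-open and dense subset of $\mathfrak U$. Hence, on an open and dense subset of $\mathfrak U$, all equilibrium states have positive lower Fourier dimension.
\end{theorem}

On surfaces we can say more. When $d_u=1$, unstable manifolds carry smooth affine structures that are preserved by $f$ (see \cite[Section 5.3]{Le24}). We use affine coordinates whose derivative is comparable to $1$.

\begin{definition}
The set $\Omega$ is \emph{$u$-linear} if for every $N$ there is $C_N$ such that all local stable holonomies $h$, read in affine coordinates, satisfy
$$|h(z')-h(z)-h'(z)(z'-z)|\le C_N|z'-z|^N\qquad(z,z'\in\Omega).$$
\end{definition}

\begin{theorem}\label{surface}
Suppose that $\dim M=2$ and that $\Omega$ is not $u$-linear. Then every equilibrium state has power decay in the unstable direction for $C^{1+\beta}$ phases, for all $\beta>0$.
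\end{theorem}

\begin{corollary}\label{torus}
Let $f$ be a $C^\infty$ Anosov diffeomorphism of $\mathbb T^2$ and let $\beta>0$. An equilibrium state $\mu$ has power decay in the unstable direction for $C^{1+\beta}$ phases if and only if $\ln|df_{|E^u}|$ is not cohomologous to a constant, or $\mu$ is the measure of maximal entropy. In particular, the measure of maximal entropy always has positive lower Fourier dimension.
\end{corollary}

\begin{remark}
Theorem \ref{surface} contains all smooth surface maps satisfying (QNL). Indeed, $\Delta$ is an increment of $\ln|h'|$. In the $u$-linear case it is therefore $O(e^{-Nn})$, for every $N$, on pairs of points sharing $n$ future symbols. These pairs have measure at least $e^{-Cn}$, so (QNL) fails.

The theorem also reaches maps with $\Delta\equiv0$. Take a horseshoe with two affine branches of linear parts $\left(\begin{smallmatrix}3&s_a\\0&1/4\end{smallmatrix}\right)$, where $s_0\ne s_1$ are small. The slope of $E^s$ varies by about $12^{-n}$ between points at unstable distance about $3^{-n}$. It has zero derivative without being flat, so (NS) holds.

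The $u$-linear class must be excluded in some way. It contains the product of two triadic Cantor sets, and questions of Diophantine nature; see also \cite{ABRS26}.
\end{remark}

\begin{remark}
In dimension at least three we do not obtain an exact dichotomy. A condition involving every direction is needed, as a product with a linear automorphism shows. However, (NS) is not necessary, in view of \cite[Theorem 4.1.8]{Le24}. Our exponents are not explicit, and $f$ is $C^\infty$, as in \cite{Le25}, whereas the conditional theorem of \cite{Le24} only needs $C^{2+\alpha}$.
\end{remark}

The general scheme, flattening followed by non-concentration, is that of Khalil \cite{Kh23} and Baker--Khalil--Sahlsten \cite{BKS24}. Their flattening theorem needs affine non-concentration at Euclidean scales, which we do not have. We prove a substitute by combining the damping of Dolgopyat \cite{Do98}, in the spirit of Dyatlov--Jin \cite{DJ18}, with the counting argument of Erd\H os and Kahane \cite{Er40,Ka71}. Exploiting the non-smoothness of invariant distributions is the idea behind the templates of Tsujii--Zhang \cite{TZ23}, used in \cite{Le24,Le25} and extended to higher order in \cite{EPZ23}. The paper is organized as follows.
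\begin{itemize}
\item Section 2 introduces \emph{observables}, which are polynomials in the jets of stable manifolds.
\item Section 3 shows that finite-dimensional spaces of observables behave well at most scales. This replaces bounded distortion.
\item Section 4 reduces Fourier decay to a non-concentration estimate, under (ND) alone.
\item Sections 5 and 6 check this estimate under (NS) and on surfaces.
\item The appendix proves Theorem \ref{generic}.
\end{itemize}

\section{Preliminary facts}

\subsection{Charts, coding and equilibrium states}

The facts in this subsection are classical \cite{Bo75,KH95}. We use an adapted metric. Fix $\theta<1\le\Lambda$ such that $df^{-1}_{|E^u}$ and $df_{|E^s}$ have norm less than $\theta$, and $df^{\pm1}$ have norm less than $e^\Lambda$ near $\Omega$. Put $\vartheta:=\theta^{1/2}$.

For $p\in\Omega$, choose a small chart $(z,y)\in\mathbb R^{d_u}\times\mathbb R^{d_s}$ centered at $p$, in which $\D_p:=\{y=0\}$ is a local unstable disc. We can arrange that these charts form a $C^\infty$-bounded family and that $f^{-1}$ induces a $\theta$-contraction $g_p:\D_{fp}\to\D_p$. For $z\in\D_p\cap\Omega$, the local stable manifold of $z$ is a graph $\{(X_z(y),y)\}$ with uniformly bounded derivatives. Let $X^{(l)}(z)$ be the $l$-th Taylor coefficient of $X_z$ at $0$.

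Take a Markov partition $(R_a)$ that is much finer than the charts. Points of $R_a$ are written $p(\omega,x)$, with a \emph{past} $\omega\in\Sigma_a^-$ and a \emph{future} $x\in\Sigma_a^+$. A cylinder has \emph{depth} $n$ if it fixes $n$ symbols besides $a$. For a future cylinder $J$ of depth $|J|$, let $\omega J$ be the past obtained by appending its word to $\omega$. Then $f^{|J|}$ maps $p(\omega,J)$ onto the full unstable slice $U(\omega J)$, where $U(\omega):=p(\omega,\Sigma^+_a)$. We call all the sets $p(\omega,J)$ \emph{slices}. Each is infinite and is the closure of its interior in $\Omega\cap W^u$. Let $W(\omega)$ be a local unstable manifold containing $\D_p$ for all $p\in U(\omega)$. We shrink discs slightly when needed.

Points sharing $n$ future symbols have local stable manifolds that are $O(\theta^n)$-close. By interpolation, they are $O(\vartheta^n)$-close in every $C^l$. The same holds for pasts and unstable manifolds.

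Fix an equilibrium state $\mu$. On $R_a$ it is the image of $\varrho\cdot\mu^-\otimes\mu^+$, where $\varrho$ is H\"older and $\mu^\pm$ are probability measures on $\Sigma^\pm_a$. For some $p_0>0$, each cylinder carries at least a proportion $p_0$ of the mass of its parent. The next lemma is a form of \cite[Lemma 2.5.7]{Le24}.

\begin{lemma}[Tree lemma]\label{tree}
Let $\mathfrak d\ge0$ be a function on $(\Sigma_a^-)^2$. Suppose that there are $L_1$ and $c\in(0,1)$ such that every cylinder of depth $n$ contains two cylinders of depth $n+L_1$ between which $\mathfrak d\ge c^{n+1}$. Then there are $C,\gamma_0>0$, depending only on $L_1,c,p_0$, such that $\mu^-(E)\le C\sigma^{\gamma_0}$ whenever $\mathfrak d\le\sigma$ on $E\times E$.

The hypothesis holds for $\mathfrak d(\omega,\omega')=\dist(p(\omega,x),p(\omega',x))$, uniformly in $x$.
\end{lemma}

\begin{proof}
As long as $c^{n+1}>\sigma$, the set $E$ misses one of the two subcylinders of each cylinder of depth $n$. A proportion $p_0^{L_1}$ of the mass is thus discarded every $L_1$ levels. For the last claim, compactness shows that each full stable slice contains two subcylinders of bounded depth at distance bounded below. Now apply $f^n$, which shrinks distances by a factor at most $e^{\Lambda n}$.
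\end{proof}

\subsection{Observables}

Give weight $l$ to the entries of $X^{(l)}$. Let $\E_r$ be the space of polynomials of weighted degree at most $r$ in these entries. An \emph{observable} is a smooth map $c$ from a piece, read in a chart, to $\E_r$. Its \emph{value} at $z\in\Omega$ is
$$\langle c\rangle(z):=c(z)\big(X^{(1)}(z),\dots,X^{(r)}(z)\big).$$
A \emph{relation} is an observable whose value vanishes identically. An observable of weight one has the form $e+\langle c_1,X^{(1)}\rangle$, and its \emph{rank} is that of the matrix $c_1$.

\begin{lemma}\label{obs}
\begin{enumerate}
\item Observables are sections of a vector bundle over the unstable manifolds, on which $f$ acts with $\langle Ac\rangle=\langle c\rangle\circ f^{-1}$. In charts,
\begin{equation}\label{cocycle}
(Ac)(z)=B_p(z)\,c(g_p(z)),
\end{equation}
where $B_p^{\pm1}$ are uniformly bounded in $C^\infty$. In weight one, the rank is preserved.
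\item Let $y=v(z)$ be a graph over $\D_p$ with $\|v\|_{C^{r+1}}\le\sigma$ small. Let $h(z)$ be the $z$-coordinate of its intersection with $W^s_{loc}(z)$. For any function $\varphi(z)$, there is an observable $c$ of weight at most $r$ such that
$$\varphi\circ h=\langle c\rangle+O(\|\varphi\|_{C^{r+1}}\sigma^{r+1}).$$
Its coefficients are universal polynomials in the derivatives of order at most $r$ of $v$ and $\varphi$, linear in $\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(F,G)$ be a local diffeomorphism with $G(z,0)=0$. Along a graph $(X(y),y)$, the coefficient of $y^l$ has weight at most $l$ in $F$, and at most $l-1$ in $G$. The linear coefficient $\partial_yG(z,0)$ of $G$ does not involve $X$. Invert the second series and substitute in the first: the $l$-th coefficient of the image graph has weight at most $l$. For $l=1$ it is $(\partial_zF\,X^{(1)}+\partial_yF)(\partial_yG)^{-1}$. Applied to $f^{\pm1}$ and to changes of charts, this gives the first point.

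For the second, let $y(s)$ solve $y=s\sigma^{-1}v(X_z(y))$, and expand $\varphi(X_z(y(s)))$ to order $r$ on $s\in[0,\sigma]$. By induction, the coefficient of $s^l$ has weight at most $l-1$ in $y(s)$, and at most $l$ in $X_z(y(s))$.
\end{proof}

In a chart, $\pi^sw=(X^{(1)}v,v)$, where $v$ is the $y$-component of $w$. So (NS) forbids exactly the relations $e+\ell X^{(1)}v$ where the covector $\ell$ and the vector $v$ are smooth and nowhere zero.

\begin{lemma}\label{flat}
Under (ND), a smooth function that vanishes on a slice is flat at every point of that slice. Under (ND) and (NS), the same is true of a weight one observable of rank at most one whose value vanishes on a slice.
\end{lemma}

\begin{proof}
Otherwise, let $l\ge1$ be the least order of a derivative that is nonzero at some interior point of the slice. A derivative of order $l-1$ vanishes on the slice and has nonzero gradient at that point. This contradicts (ND).

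For the second claim, if $c_1\ne0$ at an interior point, then $c_1$ factors smoothly nearby as $\ell\otimes v$, which contradicts (NS). So $c_1$, and then $e$, vanish on the slice, and the first claim applies.
\end{proof}

\section{Orders of magnitude at most scales}

\subsection{Jets along an orbit}

In this subsection $A$ is any cocycle of the form (\ref{cocycle}), for instance an exterior power of the action on $\E_r$. We write $\|\cdot\|_N$ for the $C^N$ norm on a disc, and $|j^kc|$ for the Euclidean norm of the $k$-jet. Jets are taken at the center unless stated otherwise.

\begin{lemma}\label{jets}
There is $\Lambda_A$ such that, for all $n$ and all $N>k\geq 0$:
\begin{enumerate}
\item $\|A^nc\|_N\le C_Ne^{\Lambda_An}\|c\|_N$ and $|j^kA^nc|\le C_ke^{\Lambda_An}|j^kc|$;
\item $|j^kc|\le C_ke^{(\Lambda_A+\Lambda k)n}|j^kA^nc|$, at any pair of corresponding points;
\item if $j^kc=0$, then $\|A^nc\|_N\le C_Ne^{\Lambda_An}\theta^{(k+1)n}\|c\|_N$.
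\end{enumerate}
\end{lemma}

\begin{proof}
Write $A^nc=B^{(n)}\cdot c\circ g^{(n)}$. By the chain rule, each derivative of $g^{(n)}$ is $O(\theta^n)$, and $\|B^{(n)}\|_N\le C_Nn^N\sup\|B\|^n$. This gives the first point. For the third, use also that derivatives of $c$ of order $l\le k+1$ are $O(\theta^{(k+1-l)n}\|c\|_N)$ on the range of $g^{(n)}$.

Finally, the action of $A^{-1}$ on $k$-jets is block triangular. Its diagonal blocks have norm at most $\sup\|B^{-1}\|e^{\Lambda k}$, and its other blocks are bounded. Polynomial factors in $n$ are absorbed in $\Lambda_A$.
\end{proof}

Without conformality, the norm of $A^tc$ need not be controlled by a jet of fixed order at all times. A variant of Pliss's lemma shows that it is controlled at most times.

\begin{lemma}\label{pliss}
Fix integers $D,k_0$ and $\delta\in(0,1)$. There are $k$ and constants $C_N$ with the following property. Let $Z$ be a $D$-dimensional space of smooth sections on $\D_p$ such that
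$$\|c\|_N\le R_Ne^{n/\delta}|j^{k_0}c|\qquad(c\in Z,\ N\ge0).$$
If $n$ is large enough in terms of $R_k$, then all but $\delta n$ of the integers $t\in[1,n]$ satisfy
\begin{equation}\label{control}
\|A^tc\|_N\le C_N(1+R_Ne^{-t})\,|j^kA^tc|\qquad(c\in Z,\ N>k).
\end{equation}
\end{lemma}

\begin{proof}
Let $k\ge k_0$, to be chosen at the end. Then $m_t(c):=|j^kA^tc|$ is a Euclidean norm on $Z$. Take a basis that is orthonormal for $|j^{k_0}\cdot|$, and let $a_t$ be the logarithm of its volume for $m_t$. By hypothesis, and by Lemma \ref{jets}(2) at order $k_0$,
$$a_0\le Dn/\delta+O(1),\qquad a_n\ge-D(\Lambda_A+\Lambda k_0)n-O(1).$$
The sequence $b_t:=\max_{t\le t'\le n}(a_{t'}-D\Lambda_At')$ is nonincreasing. By Lemma \ref{jets}(1), it is within $O_k(1)$ of $a_t-D\Lambda_At$. Hence $b_0-b_n\le\Lambda'n$ for large $n$, where $\Lambda'$ \emph{does not depend on $k$}.

Call $t$ bad if $b_{t-i}-b_t>3\Lambda'i/\delta$ for some $i\le t$. Selecting such intervals $(t-i,t]$ greedily from the right, we cover the bad times by disjoint intervals of total length at most $\delta n/3$. Let $t\ge\delta n/3$ not be bad. The singular values of the identity $(Z,m_{t-i})\to(Z,m_t)$ are $O(e^{\Lambda_Ai})$, and their product is $\gtrsim e^{-3\Lambda'i/\delta}$. Therefore
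$$m_{t-i}(c)\le C_ke^{\Lambda''i}m_t(c)\qquad(c\in Z,\ 0\le i\le t),$$
where $\Lambda''$ does not depend on $k$.

Let $P_i$ be the Taylor polynomial of degree $k$ of $A^ic$. Then
$$A^tc=P_t+A^t(c-P_0)+\sum_{i=0}^{t-1}A^i(AP_{t-i-1}-P_{t-i}),$$
and the sections in parentheses have zero $k$-jet. By Lemma \ref{jets}(3),
$$\|A^tc\|_N\lesssim\sum_{i=0}^t\big(e^{\Lambda_A}\theta^{k+1}\big)^im_{t-i}(c)+\big(e^{\Lambda_A}\theta^{k+1}\big)^t\|c\|_N .$$
Moreover $\|c\|_N\lesssim R_Ne^{3t/\delta^2}e^{(\Lambda_A+\Lambda k_0)t}m_t(c)$. Taking $k$ large gives (\ref{control}).
\end{proof}

\subsection{Tame cylinders}\label{sec:tame}

Assume (ND), and fix integers $r,r'$ and a symbol $a$. Let $m\ge0$ be the largest number of pointwise independent relations of weight at most $r$ that exist on some piece. Choose such a piece and such relations, and let $\kappa$ be their exterior product ($\kappa=1$ if $m=0$). After shrinking the piece to a coordinate disc, complete the relations to a frame with observables $b_1=1,b_2,\dots$ After applying an iterate of $f$, we may assume that the piece contains the closure of $W(\omega_*)$ for some $\omega_*\in\Sigma_a^-$. Set
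$$\V:=\Big\{\sum_iP_ib_i\ :\ P_i\text{ a polynomial of degree at most }r'\Big\},\qquad D:=\dim\V .$$
We regard $u\in\V$ as the function $x\mapsto\langle u\rangle(p(\omega_*,x))$ on $\Sigma_a^+$. For a cylinder $J$, define the H\"older seminorm
$$\|u\|_J:=\sup_{J'\subset J}\vartheta^{|J|-|J'|}\osc_{J'}u,$$
so that $\|u\|_{J'}\le\vartheta^{|J'|-|J|}\|u\|_J$ for $J'\subset J$.

For $x\in J$, let $|u|_{J,x}$ be the norm of the $D$-jet of $A^{|J|}u$ at $f^{|J|}p(\omega_*,x)$, modulo jets of sections of the subbundle defined by $A^{|J|}\kappa$. By Lemma \ref{jets}(2), there is $\Lambda_\V$, depending only on $r$ and $D$, such that
$$|u|_{J,x}\lesssim e^{\Lambda_\V(|J'|-|J|)}|u|_{J',x}\qquad(x\in J'\subset J).$$

\begin{definition}
A cylinder $J$ is \emph{$R$-tame} if, for all $u\in\V$ and $x\in J$,
$$R^{-1}|u|_{J,x}\le\sup_J|u|\le R|u|_{J,x},\qquad\|u\|_J\le R\sup_J|u| .$$
\end{definition}

Since $\V$ contains the constants, we may apply this to $u-u(x)$. For $R$-tame cylinders $J'\subset J$ we obtain, with $R'=O(R^3)$ and $R'\geq 1$,
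\begin{equation}\label{tame}
\|u\|_J\le R\osc_Ju,\qquad\|u\|_J\le R'e^{\Lambda_\V(|J'|-|J|)}\|u\|_{J'} .
\end{equation}

Cut the depths into \emph{blocks} $[iL,(i+1)L)$. A block is \emph{regular} for $x$ if $x$ lies in an $R$-tame cylinder whose depth is in the first half of the block.

\begin{proposition}\label{regular}
For every $\delta_1\in(0,1)$ there is $R$ such that, for all large $L$ and then all large $n$,
$$\mu^+\{x:\ \text{more than $\delta_1n$ of the first $n$ blocks are not regular for }x\}\le e^{-n}.$$
\end{proposition}

\begin{proof}
\underline{Step 1: controlled cylinders.} Apply Lemma \ref{pliss} to $\mathbb R\kappa$ and to $Z:=\V\wedge\kappa$, with $k_0=r'$ and $\delta=\delta_1/20$. Its hypothesis holds uniformly at all points of $U(\omega_*)$, since a polynomial is determined by its $r'$-jet. Call $J$ \emph{controlled} if (\ref{control}) holds for both spaces at time $|J|$, for some base point in $p(\omega_*,J)$. Along every $x$, all but $\delta_1nL/10$ of the first $nL$ cylinders are controlled.

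\underline{Step 2: tame descendants.} We claim that there are $R,L_0$ such that every controlled cylinder contains an $R$-tame cylinder at most $L_0$ levels deeper.

Suppose that controlled cylinders $J_i$ contradict this for $R=L_0=i$. Normalize $A^{|J_i|}\kappa$, and a basis of $A^{|J_i|}Z$, to be orthonormal for the $k$-jet norm. Along a subsequence, the pasts $\omega_*J_i$ converge to some $\omega$, and the base points converge to some $q\in U(\omega)$. The charts and the sections converge in $C^\infty$, by (\ref{control}). The limits are a multivector $\kappa_\infty$ that is not flat at $q$, and a $D$-dimensional space $Z_\infty$ of sections with linearly independent Taylor series at $q$.

We use the following classical fact \cite[Theorem 3]{BoD10}: $D$ linearly independent real formal power series have a nonzero generalized Wronskian, formed with derivatives of order less than $D$. It extends to vector valued series by pairing them with a vector of new variables. So some $D\times D$ minor of the matrix of $D$-jets of a basis of $Z_\infty$ is not flat at $q$. Neither is its product with a suitable component of $\kappa_\infty$. By Lemma \ref{flat}, this product is nonzero at some point of $U(\omega)$. Choose a closed ball $B$ around that point on which it does not vanish, and a cylinder $I$ with $p(\omega,I)$ inside $B$.

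On $B$, the normalized multivectors define smooth subbundles $\mathcal N_i\to\mathcal N_\infty$ of rank $m$, whose sections have zero value on the slices. Exterior multiplication by these multivectors identifies our spaces with spaces $\V_i\to\V_\infty$ of sections of the quotient bundles. At each point of $B$, the $D$-jet is injective on $\V_\infty$.

A nonzero $c\in\V_\infty$ cannot have zero value on $p(\omega,I)$. Indeed, by Lemma \ref{flat}, it is nonzero at an interior point of that slice, and we would obtain $m+1$ independent relations on a piece. So the following are all norms on $\V_\infty$: the supremum of the value on $p(\omega,I)$, the $C^1(B)$ norm, and the $D$-jet at any point of $B$. They are therefore uniformly equivalent on $\V_i$ for large $i$. The $C^1$ norm bounds the H\"older seminorm of the value. Thus the cylinders $J_iI$ are $R$-tame for a fixed $R$, a contradiction.

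\underline{Step 3: large deviations.} Call a block \emph{unlucky} if it is not regular, although at least $L/4$ of its first $L/2-L_0$ depths are controlled. Select the controlled depths greedily, more than $L_0$ apart. They are stopping times, and each is followed by a tame cylinder with conditional probability at least $p_0^{L_0}$. Given the previous blocks, a block is thus unlucky with probability at most
$$q_L:=(1-p_0^{L_0})^{\lfloor L/(4L_0+4)\rfloor}.$$
More than $\delta_1n/2$ blocks are unlucky with probability at most $2^nq_L^{\delta_1n/2}$, which is at most $e^{-n}$ for large $L$. Any other irregular block contains at least $L/5$ uncontrolled depths. By Step 1, there are at most $\delta_1n/2$ such blocks.
\end{proof}

\section{Reduction to a non-concentration estimate}

\subsection{Damping}

We keep the notation of Section \ref{sec:tame}. For a cylinder $J$, define an oscillatory integral and a maximal function of Peetre type:
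$$F_J(u):=\frac1{\mu^+(J)}\int_Je^{iu}d\mu^+,\qquad M_J(u):=\sup_{h\in\V}\frac{|F_J(u+h)|}{1+\|h\|_J}.$$
Then $|F_J|\le M_J\le1$, $M_J>0$, and $M_J(u+h)\le(1+\|h\|_J)M_J(u)$. We also have, with an absolute constant,
\begin{equation}\label{bern}
|F_J(u+h)-e^{ih(x)}F_J(u)|\le C\|h\|_JM_J(u)\qquad(x\in J,\ \|h\|_J\le1).
\end{equation}
To see this, put $s=\|h\|_J$, which we may assume positive. The function $G(t):=e^{-ith(x)/s}F_J(u+th/s)$ has spectrum in $[-1,1]$. So $G'$ is the convolution of $G$ with a fixed Schwartz function. Since $|G(t)|\le(1+|t|)M_J(u)$, we get $|G'|\le CM_J(u)$ on $[0,1]$.

Let $J'$ range over the subcylinders of $J$ that are $L$ levels deeper, with relative masses $p_{J'}\ge p_0^L$. Put $S_J(u)^2:=\sum p_{J'}M_{J'}(u)^2$. Since $F_J=\sum p_{J'}F_{J'}$,
\begin{equation}\label{sub}
|F_J(u+h)|\le(1+\vartheta^L\|h\|_J)\,S_J(u).
\end{equation}
In particular $M_J\le S_J$. Say that $u$ is \emph{damped} at $J$ if $M_J(u)<(1-\eta)S_J(u)$. The next lemma shows that undamped functions form tight clusters.

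\begin{lemma}\label{cluster}
Let $L$ be large in terms of $R$, and let $r_0>0$. There is $\eta>0$ with the following property. Let $I\subset J$ be $R$-tame with $|I|\le|J|+L/2$, and let $u,u'\in\V$ be undamped at $J$. If $\|u'-u\|_I\le1$, then $\|u'-u\|_I\le r_0$.
\end{lemma}

\begin{proof}
Write $o(1)$ for quantities that tend to $0$ with $\eta$, when $L$ is fixed. Choose $h$ with $|F_J(u+h)|\ge(1-2\eta)(1+\|h\|_J)S_J(u)$. By (\ref{sub}), $\|h\|_J=o(1)$. By (\ref{bern}), $|F_J(u)|\ge(1-o(1))S_J(u)$. Now
$$\sum p_{J'}|F_{J'}-F_J|^2+\sum p_{J'}\big(M_{J'}^2-|F_{J'}|^2\big)=S_J^2-|F_J|^2,$$
and all terms on the left are nonnegative. So, for every $J'$,
$$F_{J'}(u)=(1+o(1))F_J(u),\qquad M_{J'}(u)\le2|F_J(u)|.$$
The same holds for $u'$.

Now let $h:=u'-u$. For $J'\subset I$ we have $\|h\|_{J'}\le\vartheta^{L/2}\|h\|_I$. Apply (\ref{bern}) on each such $J'$ and divide by $F_J(u)$:
$$\Big|\frac{F_J(u')}{F_J(u)}-e^{ih(x)}\Big|\le C\vartheta^{L/2}\|h\|_I+o(1)\qquad(x\in I).$$
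As $\osc_Ih\le1$, this gives $\osc_Ih\le C\vartheta^{L/2}\|h\|_I+o(1)$. For $CR\vartheta^{L/2}\le1/2$, the first inequality in (\ref{tame}) yields $\|h\|_I=o(1)$.
\end{proof}

\subsection{The flattening estimate}

Consider a measurable family of real functions $\varphi_\omega$ on $W(\omega)$, $\omega\in\Sigma_a^-$. We write $\varphi_\omega(x)$ for $\varphi_\omega(p(\omega,x))$. A set $E$ of pasts is \emph{coherent} on a cylinder $I$ if
$$\osc_I(\varphi_\omega-\varphi_{\omega'})\le2\qquad(\omega,\omega'\in E).$$

\begin{proposition}\label{reduction}
Assume (ND) and let $\delta>0$. There are $N$ and $\varepsilon>0$ such that, for every large $T$, there is an integer $t_0\in[\frac\delta4\ln T,\frac\delta2\ln T]$ with the following property. Suppose that $\|\varphi_\omega\|_{C^N}\le T$ for all $\omega$. For each cylinder $J$ of depth $t_0$, let $G_J\subset\Sigma_a^-$ be measurable. Then
$$\sum_J\mu^+(J)\int_{G_J}|F_J(\varphi_\omega)|\,d\mu^-(\omega)\le T^{-\varepsilon}+T^\delta\,\mathfrak m^{1/2}.$$
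Here $\mathfrak m$ is the supremum of $\mu^-(E)$ over all $J$ and all $E\subset G_J$ that are coherent on some cylinder $I\subset J$ of depth at most $\delta\ln T$.
\end{proposition}

\begin{proof}
\underline{Step 1: approximation in $\V$.} We choose $r,r',N$, depending only on $\delta$, so that for all $\omega$ and $J$ there is $u_{\omega,J}\in\V$ with
\begin{equation}\label{approx}
|\varphi_\omega-u_{\omega,J}|\le T^{-1}\quad\text{on }J.
\end{equation}
Fix $K$ with $e^{\Lambda/K}\le\vartheta^{-1}$. Put $t_1:=\lfloor t_0/K\rfloor$ and pick $x\in J$. In the chart at $f^{t_1}p(\omega_*,x)$, the unstable manifold of $f^{t_1}p(\omega,x)$ is a graph of $C^{r+1}$ norm $O(\vartheta^{t_1})$. On this graph, $\varphi_\omega\circ f^{-t_1}$ has $C^N$ norm $O(T)$. Lemma \ref{obs}(2) provides an observable $c$, with $\|c\|_{N-r}\lesssim T$, whose value equals $\varphi_\omega$ on $J$ up to $O(T\vartheta^{rt_1})$. Choose $r$ so that this is $O(T^{-2})$.

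The observable $A^{-t_1}c$ is defined on a ball of radius $\gtrsim e^{-\Lambda t_1}$, which contains $p(\omega_*,J)$. Write it as $\sum Q_ib_i$ plus a relation. By Lemma \ref{jets}(2), with $N:=r+r'+2$, the derivatives of order $r'+1$ of the $Q_i$ are $O(Te^{(\Lambda_A+\Lambda(r'+1))t_1})$. Replace each $Q_i$ by its Taylor polynomial of degree $r'$ at $p(\omega_*,x)$. The error on $J$ is
$$\lesssim Te^{\Lambda_At_1}\big(e^{\Lambda t_1}\theta^{t_0}\big)^{r'+1}\le Te^{\Lambda_At_1}\vartheta^{(r'+1)t_0},$$
which is $O(T^{-2})$ for large $r'$. This proves (\ref{approx}), and $u_{\omega,J}$ is measurable in $\omega$.

\underline{Step 2: the parameters.} The space $\V$ is now fixed. We choose, in this order: a small $\delta_1$, depending on $\delta$ and $\V$; the constant $R$ of Proposition \ref{regular}; a large $L\ge\ln R'$; the number $r_0:=(R'e^{2\Lambda_\V L})^{-1}$; and $\eta$ as in Lemma \ref{cluster}. Take $t_0$ divisible by $L$. Let $n:=\lceil C_0L^{-1}\ln T\rceil$, where $C_0\geq\delta$ is a constant, fixed before $\delta_1$, such that $\theta^{nL/2}\le T^{-2}$.

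Consider the blocks of index $i\in[t_0/L,n)$. Say that block $i$ is damped for $(u,x)$ if $u$ is damped at the cylinder of depth $iL$ containing $x$. Iterating the identity $M_J^2=(M_J/S_J)^2\sum p_{J'}M_{J'}^2$ gives
$$|F_J(u)|^2\le(1-\eta)^{\delta_1n}+\frac{\mu^+\{x\in J:\text{ at most $\delta_1n$ blocks are damped for }(u,x)\}}{\mu^+(J)} .$$
Take $u=u_{\omega,J}$, integrate, and use Fubini's theorem and Proposition \ref{regular}. By Cauchy--Schwarz and (\ref{approx}), it remains to prove the following. If $x\in J$ has at most $\delta_1n$ irregular blocks, then
\begin{equation}\label{goal}
\mu^-\{\omega\in G_J:\text{ at most $\delta_1n$ blocks are damped for }(u_{\omega,J},x)\}\le T^{2\delta}\mathfrak m .
\end{equation}

\underline{Step 3: counting.} For small $\delta_1$, there are at most $T^\delta$ possibilities for the set of damped blocks. Fix one, and let $\mathcal U$ be the corresponding set of functions $u_{\omega,J}$. In the first half of each regular block, choose a tame cylinder containing $x$. This gives $J\supset I_1\supset\dots\supset I_q$. For small $\delta_1$, we have $|I_1|\le\delta\ln T$ and $|I_q|\ge nL/2$.

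By (\ref{approx}) and (\ref{tame}), $\|u\|_{I_q}\lesssim T^{-1}$ on $\mathcal U$. So $\mathcal U$ has diameter at most $r_0$ for $\|\cdot\|_{I_q}$. We now work backwards. Suppose that a subset of $\mathcal U$ has diameter at most $r_0$ for $\|\cdot\|_{I_{l+1}}$, and let $i<i'$ be the blocks of $I_l$ and $I_{l+1}$.
\begin{itemize}
\item Suppose that $i'=i+1$ and that block $i$ is undamped. By (\ref{tame}), the diameter for $\|\cdot\|_{I_l}$ is at most $1$. By Lemma \ref{cluster}, it is at most $r_0$.
\item Otherwise, (\ref{tame}) shows that the subset splits into at most $(CR'e^{\Lambda_\V(i'-i+1)L})^D\le e^{C_\V(i'-i)L}$ sets of diameter at most $r_0$ for $\|\cdot\|_{I_l}$. The constant $C_\V$ depends only on $\V$.
\end{itemize}
The sum of $i'-i$ over the steps of the second kind is at most $3\delta_1n$. So $\mathcal U$ splits into at most $e^{3C_\V\delta_1nL}\le T^\delta$ sets of diameter at most $r_0\le1$ for $\|\cdot\|_{I_1}$, if $\delta_1$ was chosen small enough. By (\ref{approx}), the corresponding sets of pasts are coherent on $I_1$. This proves (\ref{goal}).
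\end{proof}

\section{The non-concentration estimates under (NS)}

In the next two lemmas we assume (ND) and (NS). We first make (NS) quantitative.

\begin{lemma}\label{loja}
There is $\Lambda_1$ such that, for each $\delta\in(0,1/3)$, the following holds for some $N$ and all large $T$. Let $|I|\le\delta\ln T$ and $p\in p(\omega,I)$. Let $e,\ell,v$ on $\D_p$ satisfy $\|e\|_N,\|\ell\|_N\lesssim T$, $\|v\|_N\lesssim1$ and $|\ell(p)||v(p)|\ge1$. Then
$$\sup_{p(\omega,I)}|e+\ell X^{(1)}v|\ge T^{-\Lambda_1\delta}|\ell(p)||v(p)|-1 .$$
\end{lemma}

\begin{proof}
Replace $e,\ell,v$ by their Taylor polynomials of degree $N-1$ at $p$. For large $N$, this changes the value by at most $1$ on the cylinders of depth at least $\delta\ln T$ around $p$. The resulting observable $c$ has rank at most one, and each of its norms is $O(T|c(p)|)$.

Apply Lemma \ref{pliss} with $D=1$, $k_0=0$ and $n=\lceil3\delta\ln T\rceil$. It gives $t\in[n/2,n]$ for which (\ref{control}) holds. By compactness and Lemma \ref{flat}, the value of $A^tc$ is then $\gtrsim|j^kA^tc|$ somewhere on the full slice at time $t$. Indeed, otherwise a normalized limit would be a non-flat relation of rank at most one. Finally, $|j^kA^tc|\ge|A^tc(f^tp)|\gtrsim e^{-\Lambda_At}|c(p)|$, where $\Lambda_A$ does not depend on $\delta$.
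\end{proof}

\begin{lemma}\label{nc1}
There is $\gamma>0$ such that, for each small $\delta$, the following holds for some $N$ and all large $T$. Let $E$ be coherent on a cylinder $I$ with $|I|\le\delta\ln T$. Suppose that, for $\omega\in E$, we have $\|\varphi_\omega\|_{C^N}\le T$, and $|d\varphi_\omega|\ge T^{1-\delta}$ on $p(\omega,I)$. Then $\mu^-(E)\le T^{-\gamma}$.
\end{lemma}

\begin{proof}
Let $\beta_0\in(0,1)$ be a H\"older exponent of $E^u$, and put $\Lambda_2:=(\Lambda_1+2)/\beta_0$. For $\omega,\omega'\in E$, let
$$\sigma(\omega,\omega'):=\max_{x\in I}\dist\big(p(\omega,x),p(\omega',x)\big).$$
We claim that $\sigma=\sigma(\omega,\omega')$ never lies in $[T^{-1/2},T^{-\Lambda_2\delta}]$.

Suppose that it does. Work in the chart at the point $p\in p(\omega,I)$ where the maximum is attained. Write $W(\omega')$ as a graph $y=v(z)$, and view $\varphi_{\omega'}$ as a function of $z$. Let $(z',y')$ be the stable holonomy image of $z\in p(\omega,I)$. Then $|z'-z|+|y'|\lesssim\sigma$, and $|dv(z')|\lesssim\sigma^{\beta_0}$ by H\"older continuity of $E^u$. Hence
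$$y'=v(z)+O(\sigma^{1+\beta_0}),\qquad z'=z+X^{(1)}(z)v(z)+O(\sigma^{1+\beta_0}).$$
Put $\ell:=d\varphi_{\omega'}$ and $e:=\varphi_{\omega'}-\varphi_\omega-e_0$, for a suitable constant $e_0=O(T)$. Coherence gives
$$\sup_{p(\omega,I)}|e+\ell X^{(1)}v|\le2+O(T\sigma^{1+\beta_0})\le 2+O(T^{1-(\Lambda_1+2)\delta}\sigma).$$
On the other hand, $|v(p)|\gtrsim\sigma$ and $|\ell(p)|\gtrsim T^{1-\delta}$. By Lemma \ref{loja}, the supremum is $\gtrsim T^{1-(\Lambda_1+1)\delta}\sigma$, a quantity that tends to infinity when $\delta$ is small. This contradiction proves the claim.

Now cover $\Sigma_a^-$ by $T^{O(\delta)}$ cylinders on which $\sigma\le T^{-\Lambda_2\delta}$. In each of them, all pairs of $E$ satisfy $\sigma<T^{-1/2}$. Lemma \ref{tree} gives $\mu^-(E)\lesssim T^{O(\delta)-\gamma_0/2}$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{main})]
We first prove an estimate along the leaves. Fix $\delta<\gamma/4$ small, and let $N$ be large enough for Proposition \ref{reduction} and Lemma \ref{nc1}. Suppose that $\|\varphi_\omega\|_{C^N}\le T$ and $\|\chi_\omega\|_{C^\alpha}\le T^{\varepsilon'}$, and that $|d\varphi_\omega|\ge T^{1-\varepsilon'}$ on $U(\omega)\cap\operatorname{supp}\chi_\omega$. We claim that, if $\varepsilon'$ is small,
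\begin{equation}\label{leaf}
\int\Big|\int e^{i\varphi_\omega}\chi_\omega\,\varrho\,d\mu^+\Big|\,d\mu^-(\omega)\lesssim T^{-\varepsilon'}.
\end{equation}
On each cylinder $J$ of depth $t_0$, the amplitude $\chi_\omega\varrho$ is constant up to $O(T^{\varepsilon'-c\delta})$, where $c=c(\alpha,\mu)>0$. Let $G_J$ be the set of $\omega$ for which $\chi_\omega$ is not identically zero on $p(\omega,J)$. For such $\omega$, we have $|d\varphi_\omega|\ge T^{1-\varepsilon'}-O(T\theta^{t_0})\ge T^{1-\delta}$ on $p(\omega,J)$. So $\mathfrak m\le T^{-\gamma}$. The left side of (\ref{leaf}) is therefore $\lesssim T^{\varepsilon'}(T^{-c\delta}+T^{-\varepsilon}+T^{-\gamma/4})$, which proves the claim.

For $C^N$ phases, apply (\ref{leaf}) in each rectangle, with $\varphi_\omega=\xi\psi$, $\chi_\omega=\chi$ and $T=C\xi^{1+\rho}$.

Now let $d_u=1$ and $\psi\in C^{1+\beta}$, with $\beta\le1$. Put $T_0:=\xi^{\beta/4}$. Stop each coded orbit at the first time $n$ at which its current past $\omega$ satisfies
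$$\xi\max_{U(\omega)}|df^{-n}_{|E^u}|\le T_0 .$$
This time is $O(\ln\xi)$, and stopping at time $n$ is a condition $\omega\in\mathcal G_n$. By invariance,
$$\int e^{i\xi\psi}\chi\,d\mu=\sum_n\int_{\{\omega\in\mathcal G_n\}}(e^{i\xi\psi}\chi)\circ f^{-n}\,d\mu .$$
For $\omega\in\mathcal G_n$, bounded distortion gives $|df^{-n}|\asymp T_0/\xi$ along $W(\omega)$. Let $\Phi_\omega$ be an affine coordinate on $W(\omega)$. Since $f^{-n}$ is affine, Taylor's formula gives
$$\xi\psi\circ f^{-n}=\text{const}+s(\omega)\Phi_\omega+O(\xi^{\rho-\beta/2})\quad\text{on }U(\omega).$$
Here $T_0\xi^{-\rho}\lesssim|s(\omega)|\lesssim T_0\xi^\rho$, unless $\chi\circ f^{-n}$ vanishes on $U(\omega)$. For each $n$, apply (\ref{leaf}) with $\varphi_\omega=s(\omega)\Phi_\omega$ and $T=CT_0\xi^\rho$. The amplitude is $\chi\circ f^{-n}$ for $\omega\in\mathcal G_n$; for other $\omega$, take the phase and amplitude to be zero. Summing over $n$ concludes the proof, for small $\rho$.
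\end{proof}

\section{The non-concentration estimates on surfaces}

Let $\dim M=2$, so that (ND) holds. In view of Theorem \ref{main}, we may assume that (NS) fails. By compactness and bounded distortion, slices have the following property: for each $l$, a slice of diameter $\sigma$ contains $l$ points at mutual distances $\asymp_l\sigma$. The same is true in the stable direction.

\begin{lemma}\label{smooth}
The local stable holonomies are restrictions of $C^\infty$ maps, with uniform bounds on all derivatives.
\end{lemma}

\begin{proof}
\underline{Step 1: $E^s$ is smooth along all unstable leaves.} On some piece, $X^{(1)}$ coincides on $\Omega$ with a smooth function. Choose a point of this piece with dense forward orbit. Pushing forward along the orbit, we obtain smooth functions $S_n$ on the corresponding discs, equal to $X^{(1)}$ on $\Omega$. They satisfy $S_{n+1}=AS_n+e_n$, where $A$ is a scalar cocycle and the $e_n$ are bounded in $C^\infty$. By Lemma \ref{jets},
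$$\|S_{n+t}\|_N\le C_Ne^{\Lambda_At}\big(\theta^{Nt}\|S_n\|_N+|j^{N-1}S_n|\big)+C_{N,t}.$$
Since $X^{(1)}$ is bounded, interpolation at $N$ separated points of a small slice gives $|j^{N-1}S_n|\le\epsilon\|S_n\|_N+C_\epsilon$ for any $\epsilon>0$. Take $N$ large, then $t$ large, then $\epsilon$ small. We get $\|S_{n+t}\|_N\le\frac12\|S_n\|_N+C$, so the $S_n$ are bounded in $C^\infty$. Passing to limits, the slope of $E^s$ extends smoothly along every unstable disc, with uniform bounds.

\underline{Step 2: nearby leaves.} Fix $r$, a small $\sigma$, and a chart at $q\in\Omega$. Choose unstable leaves $y=v_i(z)$, $0\le i\le r$, with $v_0=0$, passing through points of $\Omega\cap W^s_{loc}(q)$ at mutual distances $\asymp\sigma$. Let $y=v_{r+1}(z)$ be any leaf at distance $O(\sigma)$ from $q$. For $|z|\lesssim\sigma$ we have $|v_i|\lesssim\sigma$ and $|v_i'|\lesssim\sigma^{\beta_0}$. Let $S_i$ now denote the smooth slope of $E^s$ along the $i$-th leaf.

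For $z_0\in\Omega$ with $|z_0|\le\sigma$, let $z_i$ be the $z$-coordinate of its holonomy image on the $i$-th leaf. The function $X_{z_0}'$ takes the value $S_i(z_i)$ at $v_i(z_i)$. Let $P$ be the Lagrange polynomial of these data, for $0\le i\le r$. Then
$$z_i=z_0+\int_0^{v_i(z_i)}P(y)\,dy+O(\sigma^{r+2})\qquad(1\le i\le r+1).$$
After rescaling $z$ and $y$ by $\sigma$, the integrals are functions of $(z_0,\dots,z_{r+1})$ with bounded derivatives of all orders, and with first derivatives $O(\sigma^{\beta_0})$. By the implicit function theorem, the holonomy $z_0\mapsto z_{r+1}$ is within $O(\sigma^{r+2})$ of a function on $[-\sigma,\sigma]$ whose $l$-th derivative is $O(\sigma^{1-l})$.

\underline{Step 3: conclusion.} Let $h$ be any local holonomy, and consider an interval of small radius $\tau$ centered on $\Omega$. Put $t:=\lfloor\ln(1/\tau)/4\Lambda\rfloor$ and $\sigma:=\theta^t\ge\tau^{1/4}$. The holonomy $f^t\circ h\circ f^{-t}$ falls under Step 2. So, on our interval, $h$ is within $O(\sigma^{r+2})$ of a function whose $l$-th derivative is $O((e^{\Lambda t}/\sigma)^l)=O(\tau^{-l/2})$. Taking $r$ large, we see that $h$ is within $O(\tau^{l/2})$ of a polynomial of degree less than $l$.

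Compare the polynomials attached to two nested intervals of comparable radii $\asymp\tau$. By interpolation at $l$ separated points, their $i$-th derivatives differ by $O(\tau^{l/2-i})$. For $i<l/2$, these derivatives therefore converge as $\tau\to0$ and form a Whitney jet. The jets for different $l$ agree, because slices are perfect. Whitney's extension theorem concludes the proof.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{surface})]
Let $h$ be the holonomy from $W(\omega)$ to $W(\omega')$ in affine coordinates, with the source coordinate normalized at $p(\omega,x)$. Let $\mathfrak d_x(\omega,\omega')$ be the value of $|h''/h'|$ at that point. By Lemma \ref{smooth}, $h''$ is a uniform limit of divided differences, so $\mathfrak d$ is continuous in $(\omega,\omega',x)$. Applying $f$ to the configuration multiplies $\mathfrak d$ by $|df_{|E^u}|^{-1}$.

If $h''$ vanished on $\Omega$ for every local holonomy, then so would all higher derivatives, and $\Omega$ would be $u$-linear. So $h''\ne0$ at some point, which we may choose with dense forward orbit. After iterating, both this point and its image under $h$ lie in the interior of one rectangle. By continuity, $\mathfrak d\ge c>0$ between two fixed past cylinders, for all $x$ in a fixed future cylinder.

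Append to these two pasts the word of this future cylinder, then a connecting word, then any prescribed word of length $n$. We obtain two subcylinders of the prescribed past cylinder, a bounded number of levels deeper. Between them, $\mathfrak d_x\gtrsim e^{-\Lambda n}$ for every $x$. So Lemma \ref{tree} applies to $\mathfrak d_x$.

We can now prove the conclusion of Lemma \ref{nc1} for affine phases $\varphi_\omega=s(\omega)\Phi_\omega$. Let $E$ be coherent on $I$, with $|I|\le\delta\ln T$ and $|s(\omega)|\gtrsim T^{1-\delta}$ on $E$. For $\omega,\omega'\in E$, the holonomy is within $O(T^{\delta-1})$ of an affine map on $p(\omega,I)$. Fix $x\in I$. For small $\delta$, the slice $p(\omega,I)$ contains a subslice of diameter $\asymp T^{-1/3}$ around $p(\omega,x)$. Taking a second divided difference at three separated points of this subslice gives
$$\mathfrak d_x(\omega,\omega')\lesssim T^{\delta-1}T^{2/3}+T^{-1/3}\lesssim T^{-1/4}.$$
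Hence $\mu^-(E)\lesssim T^{-\gamma_0/4}$. This yields (\ref{leaf}) for affine phases, which is all that the last part of the proof of Theorem \ref{main} uses.
\end{proof}

\begin{proof}[Proof (of Corollary \ref{torus})]
Let $H$ conjugate $f$ to its linear part $A_0$.

Suppose that $\mathbb T^2$ is $u$-linear. The leaves are connected, so the holonomies are affine. We use the standard developing map of a transversely affine foliation. On the universal cover, there is a function $\Psi$ that is constant on stable leaves and is an affine coordinate on each unstable leaf. Deck transformations and a lift of $f$ act on $\Psi$ by affine maps. The linear parts of the deck transformations define a homomorphism $\mathbb Z^2\to\mathbb R^*$ that is invariant under $A_0$. Since $A_0-I$ has image of finite index, this homomorphism has modulus one. So $|d\Psi|$ descends to a continuous norm on $E^u$, which $f$ multiplies by a constant. Thus $\ln|df_{|E^u}|$ is cohomologous to a constant. When it is not, Theorem \ref{surface} applies.

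Suppose now that it is cohomologous to a constant. The measure of maximal entropy is then the SRB measure, and it has positive H\"older densities along unstable leaves. It has power decay: cut the leaves into intervals of length $\xi^{-1+\epsilon}$, on which the phase is almost affine and the amplitude is almost constant.

Let $\mu$ be any other equilibrium state. Then $H_*\mu$ has a nonzero Fourier coefficient at some $k\ne0$, and the same coefficient at every $({}^tA_0)^nk$. We have $({}^tA_0)^nk=t_n\ell+o(1)$, where $|t_n|\to\infty$ and $\ell$ is a linear form vanishing on the stable line of $A_0$. Locally, $\ell\circ H$ is constant on stable leaves. On unstable leaves it is a primitive of a positive H\"older density, up to sign. Since the stable foliation is $C^{1+\beta_1}$ for some $\beta_1>0$, the function $\ell\circ H$ is a $C^{1+\beta_1}$ phase with nonzero unstable derivative. In fact it is $C^\infty$: the density is smooth along unstable leaves, and Journ\'e's lemma \cite{Jo88} states that a function that is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth. For some $\chi$ in a partition of unity, $\int e^{2i\pi t_n\ell\circ H}\chi\,d\mu$ does not tend to zero. So $\mu$ does not have power decay.
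\end{proof}

\appendix
\section{Appendix: (ND) and (NS) are generic}

\begin{proof}[Proof (of Theorem \ref{generic})]
Fix a periodic point $o\in\Omega$, and follow it under perturbation. Suppose that (ND) or (NS) fails. Then some piece carries a weight one relation of rank at most one, with nonzero $1$-jet at each of its points. Choose a point of this piece in the stable manifold of the orbit of $o$. Push the relation forward along its orbit, and apply Lemma \ref{pliss} with $D=k_0=1$. A normalized limit along the times given by (\ref{control}), followed by a bounded number of iterations, gives:
\begin{center}
$(*)$\quad a relation $c$ on $\D_o$ of weight one and rank at most one, with $|j^kc|=1$ and $\|c\|_N\le C_N$ for all $N$.
\end{center}
The constants $k,C_N$ depend only on bounds for the cocycle, because $R_Ne^{-t}\to0$. Conversely, by Lemma \ref{flat}, $(*)$ is incompatible with (ND) and (NS) together.

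\underline{Openness.} Along a $C^\infty$-convergent sequence of maps, $k$ and the $C_N$ can be chosen uniformly. The basic sets, their unstable discs and their stable directions converge. So $(*)$ passes to the limit.

\underline{Density.} First perturb $f$ so that the unstable eigenvalues $\lambda_i$ and the stable eigenvalues $\nu_j$ of the return map at $o$ are multiplicatively independent. They are then non-resonant, and Sternberg's theorem \cite{St58} linearizes the return map in a $C^\infty$ chart. We use complex eigencoordinates $z_i,y_j$, and denote by $X_{ij}$ the entries of $X^{(1)}$.

Choose points $q^1,\dots,q^{d_u}\in\Omega\cap W^u_{loc}(o)$ in this chart, on distinct homoclinic orbits of $o$. Perturb $f$ near one point of each of these orbits, away from the chart and from the orbit of $o$. This moves the point $q^l$ and the matrix $X^{(1)}(q^l)$ freely and independently for each $l$, and preserves the linearization. We may thus arrange that all coordinates $q^l_i$ are nonzero and that
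$$\det\big(X_{ij}(q^l)/q^l_i\big)_{i,l}\ne0\qquad\text{for every }j.$$

Let $e+\sum c_{ij}X_{ij}$ be a relation near $o$, with Taylor coefficients $e_{\mathbf m}$ and $c_{ij,\mathbf m}$. At the $n$-th preimage of $q^l$ under the return map, $X_{ij}$ equals $\lambda_i^{-n}\nu_j^nX_{ij}(q^l)$. Evaluating the relation there gives the asymptotic expansion
$$0\sim\sum_{\mathbf m}e_{\mathbf m}(q^l)^{\mathbf m}(\lambda^{-\mathbf m})^n+\sum_{\mathbf m,j}\Big(\sum_ic_{ij,\mathbf m-\mathbf e_i}\frac{X_{ij}(q^l)}{q^l_i}\Big)(q^l)^{\mathbf m}(\lambda^{-\mathbf m}\nu_j)^n .$$
Here $\mathbf e_i$ is the $i$-th basis vector, and coefficients with a negative index are zero. The numbers $\lambda^{-\mathbf m}$ and $\lambda^{-\mathbf m}\nu_j$ are pairwise distinct and tend to $0$ as $|\mathbf m|\to\infty$. So every coefficient of the expansion vanishes. By the determinant condition, the relation is flat at $o$. Hence $(*)$ fails, and (ND) and (NS) hold.

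The last assertion of the theorem follows by applying this, and Theorem \ref{main}, to $f$ and to $f^{-1}$.
\end{proof}

\end{document}
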